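\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ur}{\mathrm{ur}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Cubic hypersurfaces and the parity conjecture]{Rational points on cubic hypersurfaces\\ and the parity conjecture}
\author{Claude}
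\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hasse principle for non-singular cubic hypersurfaces of dimension $6$ over $\QQ$ is deduced from the parity conjecture for elliptic curves of $j$-invariant $0$ over number fields of degree $32$. For a general hypersurface only totally real fields are needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset \PP_\QQ^{n-1}$ be a non-singular cubic hypersurface. It is expected that $X$ satisfies the Hasse principle whenever $n\geq 5$. Heath-Brown \cite{hb10} showed that $X(\QQ)\neq\emptyset$ for $n\geq 10$, a result which Bonolis, Browning, Glas and Wang \cite{BBGW} have recently extended to singular hypersurfaces. The case $n=9$ was settled by Hooley \cite{nonary} in 1988, and the case $n=8$ is open.

Hooley \cite{oct} has treated $n=8$ under his ``Hypothesis HW''. This asks for the analytic continuation, functional equation and Riemann hypothesis for the Hasse--Weil $L$-functions of the hyperplane sections of $X$. For a general $X$ even the continuation is unknown. Over $\FF_q(t)$ these properties are theorems, and Browning and Vishe \cite{BV} used them to handle $n=8$ in characteristic greater than $3$. Tian \cite{tian} later reached $n\geq 6$ over global function fields of characteristic greater than $5$, by geometric methods that have no known counterpart over $\QQ$.

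A second line of attack, based on elliptic curves, has been developed for diagonal forms. Heath-Brown \cite{hb99} solved certain diagonal cubic equations under a parity conjecture, and Swinnerton-Dyer \cite{swd} treated diagonal cubic threefolds over $\QQ$ assuming the finiteness of Tate--Shafarevich groups. The purpose of this paper is to show that this approach applies to \emph{every} non-singular cubic form in $8$ variables.

\begin{theorem}\label{t:main}
Let $X\subset\PP^7_\QQ$ be a non-singular cubic hypersurface with points over every completion of $\QQ$. Then either $X(\QQ)\neq\emptyset$, or else there is a number field $K$ of degree $32$ and an elliptic curve $E/K$ of $j$-invariant $0$ such that
\begin{equation}\label{eq:sel}
E(K)[3]=0,\qquad \Sel_3(E/K)\cong \ZZ/3\ZZ,
\end{equation}
and $E(K)$ is finite.
\end{theorem}

No such curve ought to exist. By Cassels' alternating pairing \cite{cassels4}, the $3$-primary part of its Tate--Shafarevich group would be $\QQ_3/\ZZ_3$. Its $3^\infty$-Selmer group would therefore have corank $1$. Since $E$ has a $3$-isogeny, the $3$-parity theorem (see T.~and V.~Dokchitser \cite{DD} and \v{C}esnavi\v{c}ius \cite{ces}) would then give $E$ root number $-1$. The \emph{parity conjecture} predicts that an elliptic curve of root number $-1$ has odd rank.

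\begin{corollary}\label{c:main}
Assume the parity conjecture for elliptic curves $y^2=x^3+a$ over number fields of degree $32$. Then every non-singular cubic hypersurface in $\PP^7_\QQ$ satisfies the Hasse principle.
\end{corollary}

The $L$-functions involved here are those of Hecke characters, and nothing is assumed about their zeros. It is desirable to take $K$ totally real, since Heegner points on Shimura curves are then available. This can be arranged for a general $X$.

\begin{theorem}\label{t:real}
There is a dense Zariski open subset of the space of cubic forms in $8$ variables such that, for any $X$ defined by a form in this set, the field $K$ in Theorem \ref{t:main} can be taken to be totally real.
\end{theorem}

We stress that these results fall short of an unconditional Hasse principle. Theorems \ref{t:main} and \ref{t:real} are unconditional, but we are unable to exclude the second alternative. For elliptic curves over $\QQ$, the Selmer converse theorem of OpenAI \cite{OA} shows that \eqref{eq:sel} forces rank $1$, and Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} have drawn consequences for the Hasse principle on certain surfaces. By Theorem \ref{t:real}, an extension of that converse theorem to curves of $j$-invariant $0$ over totally real fields, at the single prime $3$, would settle the case $n=8$ for general $X$.

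\medskip

Let us describe the proof. We look for a three-dimensional linear space on which the cubic form defining $X$ takes the shape $f(x,y)+g(z,w)$. The classical diagonalisation arguments of Brauer \cite{brauer} and Birch \cite{birch} require far more than $8$ variables. Instead, we fix the line $\ell$ which is to carry $f$. The candidates for the line carrying $g$ are then the $16$ lines on a quartic del Pezzo surface $S_\ell$. One of these is defined over a tower of extensions of degree $2$, $4$ and $5$, and in \S\ref{s:aux} we show that the solubility of a cubic equation descends through such a tower. This rests on the Cassels--Swinnerton-Dyer conjecture for cubic surfaces, whose proof was completed by Alexeev and Schreieder \cite{AS}.

The main difficulty is that $g$ is forced upon us. We need the surface $f+g=0$ to be everywhere locally soluble, and we need the discriminants of $f$ and $g$ to be independent modulo squares. In \S\ref{s:lines} we establish the geometric facts that secure both properties for every non-singular $X$, by studying $S_\ell$ as $\ell$ approaches a line contained in $X$.

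In \S\ref{s:selmer} we follow Swinnerton-Dyer \cite{swd} in seeking a common value of $f$ and $-g$. The independence of the discriminants lets us shrink the two relevant Selmer groups separately, one prime at a time, in the manner of Mazur and Rubin \cite{MR}. The theorems are deduced in \S\ref{s:end}. The overall plan is similar in spirit to work of Morgan and Skorobogatov \cite{MS}, who approach intersections of two quadrics through Kummer surfaces.

\section{Auxiliary facts about cubic forms}\label{s:aux}

\subsection{Notation}
Let $F$ be a non-singular cubic form on a vector space $W$ of dimension $8$, defining $X$. We write $F(x)=B(x,x,x)$, where $B$ is symmetric and trilinear. Geometric statements refer to an algebraically closed field $k$ of characteristic $0$. Lines and planes in $\PP^7$ are identified with subspaces of $W$ of dimension $2$ and $3$. The zero binary form counts as a cube.

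For a subspace $M\subset W$ we put
$$
V_M=\{y\in W: B(M,M,y)=0\}.
$$
Let $R$ be the ring of polynomial functions on $M$ and let $J=J(M)\subset R$ be the ideal generated by the quadratic forms $z\mapsto B(z,z,y)$, for $y\in W$. These forms have no common non-trivial zero, since $F$ is non-singular. Hence
\begin{equation}\label{eq:VM}
8-\dim V_M=\dim J_2\geq \dim M.
\end{equation}
Let $\rho$ be the map which sends a linear injection $\iota:k^r\to W$ to the cubic form $F\circ\iota$. If $\iota$ has image $M$ then
\begin{equation}\label{eq:diff}
\text{the differential of $\rho$ at $\iota$ has image $J(M)_3$.}
\end{equation}
In particular $\rho$ is smooth when $r=2$, since two coprime binary quadratic forms generate all binary cubic forms.

We recall some facts from Clemens and Griffiths \cite[\S\S 6--8]{CG} (see also \cite[Chap.~2]{huy}). The lines contained in $X$ cover $X$ and are parameterised by a smooth scheme of dimension $8$. A line $\lambda\subset X$ is of the \emph{first type} if $\dim V_\lambda=5$ and of the \emph{second type} if $\dim V_\lambda=6$. The lines of the second type form a family of dimension at most $4$.

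For $\lambda\subset X$ and $u\in\lambda$ we put
$$
q_u(y)=B(u,y,y).
$$
This is a quadratic form on $V_\lambda/\lambda$ which depends linearly on $u$.

The proof of the next result uses a device that goes back to Davenport \cite{dav}.

\begin{lemma}\label{l:rank}
The points $x\in X$ at which $B(x,\cdot,\cdot)$ has rank at most $r$ form a set of dimension at most $r-2$.
\end{lemma}

\begin{proof}
Let $Z$ be the affine cone over a component of this set. Let $x$ be a general point of $Z$, let $x'$ be tangent to $Z$ at $x$, and let $N$ be the kernel of $B(x,\cdot,\cdot)$. Differentiating the relation $B(x,y,\cdot)=0$ along $Z$ gives $B(x',N,N)=0$. Moreover $B(x',x,N)=0$ by the definition of $N$, and $B(x',x,x)=0$ since $F$ vanishes on $Z$. Thus $x'\in V_M$ for $M=N+kx$. As $x\notin N$, we have $\dim M\geq 9-r$, and \eqref{eq:VM} gives $\dim Z\leq r-1$.
\end{proof}

\subsection{Points of small degree}
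Alexeev and Schreieder \cite{AS}, building on work of Coray and Voisin, prove that any cubic surface, singular or not, has a rational point if it has a closed point of degree prime to $3$. We need the following consequence. Its proof uses residual intersections, as in Coray \cite{coray}, and is suggested by the theory of self-associated sets of points (see Eisenbud and Popescu \cite{EP}).

\begin{lemma}\label{l:descent}
Let $k$ be any field of characteristic $0$. If a cubic form over $k$ in at least $5$ variables has a non-trivial zero over an extension of degree $2$, $4$ or $5$, then it has one over $k$.
\end{lemma}

\begin{proof}
If the conjugates of the given zero lie in a $\PP^3$ then \cite{AS} applies. Thus we may suppose that the form has $5$ variables and that the conjugates are the coordinate vectors $e_1,\dots,e_5$, which are permuted by the Galois group. Let $Z$ be the corresponding zero-cycle.

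Let $\Theta=(\theta_{ij})$ be a skew-symmetric $5\times5$ matrix with no zero row. We associate to it the subscheme $\Gamma(\Theta)\subset\PP^4$ of length $10$ which consists of the points $e_i$ together with the tangent directions $\sum_j\theta_{ij}e_j$. Call $\Theta$ \emph{elliptic} if, over an algebraic closure, $\Gamma(\Theta)$ is the intersection of an elliptic normal quintic $C$ with a quadric $Q$.

Such a curve $C$ is unique. Indeed, the quadrics through $\Gamma(\Theta)$ are spanned by $Q$ and the five quadrics that define $C$. On restricting to $C$, we see that a linear syzygy among these six quadrics cannot involve $Q$. The five quadrics of $C$ are the Pfaffians of a skew-symmetric matrix of linear forms, whose columns are their minimal syzygies. Its columns, and hence its rows, are linearly independent over the constants. Therefore the quadrics through $C$ form the smallest space of quadrics that carries all the linear syzygies of $\Gamma(\Theta)$.

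We claim that a general $\Theta$ is elliptic. The condition is constructible, so it is enough to show that the elliptic matrices are Zariski dense over $\CC$. Let $C=\CC/(\ZZ+\tau\ZZ)$ and let $h(u)=\sqrt{\wp(u)-\wp(1/2)}$. This is an odd meromorphic function with simple poles at the lattice points, which is periodic up to sign. Choose distinct points $p_1,\dots,p_5$ of $C$ and $c_1,\dots,c_5\in\CC^*$. The functions $c_jh(u-p_j)$ form a basis for the sections of $\mathcal{O}(\sum_j p_j)\otimes\eta$, where $\eta$ has order $2$. They embed $C$ in $\PP^4$ and send $p_i$ to $e_i$. The divisor $2\sum_j p_j$ is a quadric section, and its image is $\Gamma(\Theta)$ with
$$
\theta_{ij}=c_ic_jh(p_i-p_j)\qquad (i\neq j).
$$
After normalising $p_1=0$ there are ten parameters $\tau,p_j,c_j$. By the uniqueness of $C$, the matrix $\Theta$ determines them up to countably many choices. The claim follows, since skew-symmetric matrices also depend on ten parameters.

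Now let $F_0$ be a cubic form vanishing on $Z$, and let $a_{ij}$ be its coefficient of $x_i^2x_j$. It vanishes on $\Gamma(\Theta)$ precisely when
\begin{equation}\label{eq:theta}
\sum_{j\neq i}a_{ij}\theta_{ij}=0\qquad(1\leq i\leq5).
\end{equation}
The pairs $(F_0,\Theta)$ satisfying \eqref{eq:theta} form a vector bundle over the matrices with no zero row. This bundle dominates the space of forms $F_0$. Indeed, for general $a_{ij}$ the skew-symmetric solutions of \eqref{eq:theta} have dimension at least $5$, while those with a given row equal to zero have dimension $2$. Hence, for $F_0$ in a dense open set, a general solution of \eqref{eq:theta} is elliptic. We let the Galois group act on both the entries and the indices of $\Theta$. The solutions of \eqref{eq:theta} then form a linear space defined over $k$, and so we can find an elliptic solution for which $\Gamma(\Theta)$ is defined over $k$. By uniqueness, so is $C$.

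If $F_0$ vanishes on $C$ then it vanishes on any hyperplane section of $C$. Otherwise $F_0$ cuts out a divisor $2Z+Z'$ on $C$, and $Z'$ is a hyperplane section because $2Z$ is a quadric section. In both cases $F_0$ vanishes on an effective zero-cycle of degree $5$ in a $\PP^3$ over $k$. By \cite{AS} it has a non-trivial zero over $k$.

Finally, let $F_0$ be any cubic form vanishing on $Z$ and choose $F_1$ over $k$ in the dense open set above. The preceding argument gives a zero of $F_0+s(F_1-F_0)$ over $k(s)$, which we specialise to $s=0$.
\end{proof}

\section{Orthogonal pairs of lines}\label{s:lines}

In this section we work over $\Qb$. Let $G$ be the Grassmannian of lines in $\PP^7$, which has dimension $12$. We say that $\ell,m\in G$ are \emph{orthogonal} if
\begin{equation}\label{eq:orth}
B(\ell,\ell,m)=B(\ell,m,m)=0.
\end{equation}
In this case $F(a+b)=F(a)+F(b)$ for $a\in \ell$ and $b\in m$. Let $Y\subset G\times G$ be the scheme defined by \eqref{eq:orth}. We always write $f=F|_\ell$ and $g=F|_m$. Their discriminants $D_f$ and $D_g$ are well-defined up to sixth powers.

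The lines orthogonal to $\ell$ are the lines on
$$
S_\ell=\{y\in\PP(V_\ell): B(u,y,y)=0\text{ for all $u\in\ell$}\}.
$$
Let $G^\circ\subset G$ be the open set on which $\dim V_\ell=5$ and $S_\ell$ is a smooth quartic del Pezzo surface. Its preimage $Y^\circ\subset Y$ is a finite \'etale cover of degree $16$. Our goal is the following pair of results.

\begin{lemma}\label{l:codim}
The lines $\ell$ for which $f$ is a cube, or which are orthogonal to a line contained in $X$, form a set of codimension at least $2$ in $G$.
\end{lemma}

\begin{lemma}\label{l:irred}
The variety $Y^\circ$ is non-empty and irreducible, and none of $D_f$, $D_g$ or $D_fD_g$ is a square in its function field.
\end{lemma}

\subsection{Degenerate pairs}

\begin{lemma}\label{l:dim}
Consider the pairs $(\ell,m)\in Y$ such that $f$ is not a cube and either $g=0$ or $D_f=D_g=0$. They form a set of dimension at most $10$.
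\end{lemma}

\begin{proof}
A non-zero vector $p\in\ell\cap m$ would satisfy $B(\ell,\ell,p)=0$, making $f$ a cube. Thus $M=\ell\oplus m$ has dimension $4$. In suitable coordinates $x,y$ on $\ell$ and $z,w$ on $m$, the form $F_0=F|_M$ is one of those in the following table. Here $\sigma$ is the dimension of the stabiliser of $F_0$ in $\GL_2\times\GL_2$.
\begin{center}
\medskip
\begin{tabular}{|c|c|c|c|}
\hline
$F_0$ & $\lambda$ & $\sigma$ & monomials\\
\hline\hline
$x^3+y^3$ & $x=y=0$ & $4$ & $xyz,\ xyw$\\
$x^2y$ & $x=y=0$ & $5$ & $y^3,\ y^2z,\ y^2w$\\
$x^2y+z^2w$ & $x=z=0$ & $2$ & none\\
$x^2y+z^3$ & $x=z=0$ & $3$ & $xzw$\\
\hline
\end{tabular}
\medskip
\end{center}
In each case $F_0$ is singular along the line $\lambda$, so that $\lambda\subset X$ and $M\subset V_\lambda$.

Suppose first that $\lambda$ is of the first type. Then $J=J(M)$ contains three quadrics whose restrictions to $\lambda$ span all binary quadratic forms. Hence $R/J$ is spanned by the monomials of degree at most $1$ in the two coordinates on $\lambda$. Since $J$ also contains the partial derivatives of $F_0$, the space $(R/J)_3$ is spanned by the monomials in the table. Thus it has dimension at most $\sigma-2$. By \eqref{eq:diff}, the part of $\rho^{-1}(F_0)$ under consideration has dimension at most $32-20+(\sigma-2)$. Each pair $(\ell,m)$ arises from a $\sigma$-dimensional subset of $\rho^{-1}(F_0)$, which gives the bound $10$.

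Suppose next that $\lambda$ is of the second type. Then $\lambda$ depends on at most $4$ parameters, and $M/\lambda$ is a line in $\PP(V_\lambda/\lambda)=\PP^3$. In the last two rows of the table the stabiliser of $F_0$ in $\GL_4$ has dimension $2$ and $5$, respectively, since the Jacobian ideal of $F_0$ has dimension $14$ and $11$ in degree $3$. So $M$ determines $(\ell,m)$ up to at most $2$ parameters, and the total is at most $4+4+2$.

In the first two rows we have $m=\lambda$, and $\ell$ is a complement to $\lambda$ in $M$. It therefore suffices to show that $(\lambda,M)$ depends on at most $6$ parameters. All the forms $q_u$ vanish on $M/\lambda$. If some $q_u$ is non-zero, this leaves at most $2$ parameters for $M$, which is enough. If every $q_u$ is zero then, for each $u\in\lambda$, the form $B(u,\cdot,\cdot)$ vanishes on the $6$-dimensional space $V_\lambda$ and so has rank at most $4$. By Lemma \ref{l:rank}, the line $\lambda$ then lies in a fixed variety of dimension at most $2$. This leaves at most $2$ parameters for $\lambda$ and $4$ for $M$.
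\end{proof}

\begin{proof}[Proof of Lemma \ref{l:codim}]
If $f$ is a cube then $\ell$ contains a point $x\in X$ such that $B(x,\ell,\ell)=0$. Thus $\ell/kx$ is a zero of $B(x,y,y)$ in $\PP(V_{kx}/kx)=\PP^5$. This quadratic form is non-zero unless $B(x,\cdot,\cdot)$ has rank at most $2$, which by Lemma \ref{l:rank} happens for only finitely many $x$. These lines therefore depend on at most $6+4$ parameters. The remaining lines are covered by Lemma \ref{l:dim}.
\end{proof}

\subsection{Lines close to $X$}

\begin{lemma}\label{l:pencil}
There is a line $\lambda\subset X$ of the first type for which the conics $q_u=0$ in $\PP(V_\lambda/\lambda)$ meet transversally in four points.
\end{lemma}

\begin{proof}
Let $\lambda$ be of the first type. The common zeros of the $q_u$ correspond, scheme-theoretically, to the planes $\Pi\supset\lambda$ on which $F$ is a multiple of $w^3$, where $w=0$ defines $\lambda$ in $\Pi$. Let $\mathcal{T}$ be the scheme of such flags $(\lambda,\Pi)$. It is cut out by $9$ equations in an open subset of a flag variety of dimension $17$.

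Put $J=J(\Pi)$. Three general members of $J_2$ form a regular sequence, whose quotient ring is Gorenstein with socle in degree $3$. It follows that $J_3=R_3$ if $\dim J_2\geq4$. In this case \eqref{eq:diff} shows that $\mathcal{T}$ is smooth of dimension $8$ at $(\lambda,\Pi)$.

If $\dim J_2=3$ then $V_\Pi=V_\lambda\supset\Pi$, so that $\Pi\subset X$. We claim that the planes in $X$ with $\dim J_2=3$ do not cover $X$. A first order deformation of such a plane inside $X$ is given by a linear map $\delta:\Pi\to W$ with $B(z,z,\delta z)=0$. A regular sequence of quadrics has no linear syzygy, and so $\delta(\Pi)\subset V_\Pi$. Hence the tangent space at a general point of the cone swept out by any irreducible family of these planes has dimension at most $5$. This proves the claim.

Now let $\lambda$ vary in a component of the scheme of lines which covers $X$. Over a dense open subset of this component, $\mathcal{T}$ is smooth of dimension $8$. By generic smoothness its general fibre is finite and reduced.
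\end{proof}

Fix such a line $\lambda$ and a complement $N$ to $\lambda$ in $V_\lambda$. There are coordinates on $N$ in which
\begin{equation}\label{eq:diag}
q_u(n)=l_1(u)n_1^2+l_2(u)n_2^2+l_3(u)n_3^2,
\end{equation}
for pairwise independent linear forms $l_1,l_2,l_3$ on $\lambda$. We view lines near $\lambda$ as graphs over $\lambda$, so that $F|_\ell$ becomes a cubic form on $\lambda$. The map $\ell\mapsto F|_\ell$ is smooth at $\lambda$ by \eqref{eq:diff}. Consequently, given a field $\kappa\supset\Qb$ and a cubic form $f_0$ on $\lambda$ over $\kappa$, there is a point $\ell_\ve\in G(\kappa[[\ve]])$ which reduces to $\lambda$ and satisfies
$$
F|_{\ell_\ve}=\ve f_0.
$$
Write $f_0(v)=T(v,v,v)$, with $T$ symmetric and trilinear, and put $\ve=s^2$.

\begin{lemma}\label{l:limit}
The surface $S_{\ell_\ve}$ has a model over $\kappa[[s]]$, cut out by two quadrics in $\PP^4$, with special fibre
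$$
S(f_0)=\{(v,n)\in\PP(\lambda\oplus N): q_u(n)=T(u,v,v)\text{ for all $u\in\lambda$}\}.
$$
Suppose that $S(f_0)$ is a smooth surface along a line $n=\delta v$, defined over a finite extension $\kappa_1$ of $\kappa$. Then this line lifts uniquely to a line $m\subset S_{\ell_\ve}$ over $\kappa_1((s))$, and $F|_m=s^2f_0+O(s^3)$.
\end{lemma}

\begin{proof}
Write $\hat v\in\ell_\ve$ for the vector lying over $v\in\lambda$, so that $B(\hat a,\hat b,\hat v)=\ve T(a,b,v)$. Since $\lambda$ is of the first type, $V_{\ell_\ve}$ is a direct summand of rank $5$ which reduces to $V_\lambda$. Choose a linear lifting $y\mapsto\tilde y$ from $V_\lambda$ to $V_{\ell_\ve}$. For $v\in\lambda$ put $\tilde v=\hat v+\ve r(v)$. The equation $B(\hat a,\hat b,\tilde v)=0$ gives $B(a,b,r(v))\equiv -T(a,b,v)\bmod \ve$, whence
$$
B(\hat u,\tilde v,\tilde v)\equiv-\ve T(u,v,v)\quad\text{and}\quad F(\tilde v)\equiv-2\ve f_0(v)\pmod{\ve^2}.
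$$
For $n\in N$, both $B(\hat u,\tilde v,\tilde n)$ and $B(\tilde v,\tilde v,\tilde n)$ are $O(\ve)$. Thus the vector $y=\tilde v+s\tilde n$ satisfies
\begin{align*}
B(\hat u,y,y)&=s^2\left(q_u(n)-T(u,v,v)\right)+O(s^3),\\
F(y)&=s^2\left(3q_v(n)-2f_0(v)\right)+O(s^3).
\end{align*}
The first formula provides the model. A line in the smooth locus of a surface cut out by two quadrics in $\PP^4$ has normal bundle $\mathcal{O}(-1)$, and so lifts uniquely. On $S(f_0)$ we have $q_v(n)=f_0(v)$, and the second formula gives the last assertion.
\end{proof}

Suppose that $f_0=-l_4^3-l_5^3$, where $l_1,\dots,l_5$ are pairwise independent. On putting $n_4=l_4(v)$ and $n_5=l_5(v)$, we see that $S(f_0)$ is the smooth surface
$$
\sum_{i=1}^5l_i(u)n_i^2=0\qquad(u\in\lambda).
$$
Let $[l_i,l_j]$ be the determinant of two linear forms and put
\begin{equation}\label{eq:gamma}
\gamma_i=\prod_{j\neq i}[l_i,l_j]\qquad(1\leq i\leq 5).
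\end{equation}
Lagrange interpolation gives $\sum_i l_i^3/\gamma_i=0$. Hence the $16$ lines of $S(f_0)$ are
\begin{equation}\label{eq:16}
n_i=\pm\gamma_i^{-1/2}l_i(w)\qquad (w\in\lambda),
\end{equation}
with the signs taken up to a simultaneous change. Each has the form $n=\delta v$.

\subsection{Proof of Lemma \ref{l:irred}}

First let the four coefficients of $l_4$ and $l_5$ be indeterminates, generating a field $\kappa'$ over $\Qb$. Let $\kappa\subset\kappa'$ be generated by the coefficients of $f_0=-l_4^3-l_5^3$, which are algebraically independent. The discriminant $D_{f_0}=-27[l_4,l_5]^6$ is a square in $\kappa'$ but not in $\kappa$. Lemma \ref{l:limit} shows that $\ell_\ve$ is a $\kappa((s))$-point of $G^\circ$, and so $Y^\circ$ is non-empty.

For $i\neq4$ the irreducible polynomial $[l_i,l_4]$ divides $\gamma_i$ and $\gamma_4$ exactly once, and divides no other $\gamma_j$. It follows that no non-empty product of an even number of distinct $\gamma_i$ is a square in $\kappa'$. By \eqref{eq:16}, the lines of $S(f_0)$ are all conjugate over $\kappa'$. Thus any one of them has a field of definition $\kappa_1$ which has degree $16$ over $\kappa$ and is linearly disjoint from $\kappa'$.

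The fibre of $Y^\circ$ above $\ell_\ve$ is therefore the spectrum of the field $\kappa_1((s))$, which proves that $Y^\circ$ is irreducible. At this point Lemma \ref{l:limit} gives $D_g=s^8(D_{f_0}+O(s))$. This is not a square, since $\sqrt{D_{f_0}}\notin\kappa_1$. As $Y^\circ$ is smooth, we conclude that $D_g$ is not a square in its function field.

It remains to find a divisorial valuation at which $D_f$ has order $1$ and $D_g$ has order $0$. This time take $\kappa=\Qb$. Choose a basis $e_1,e_2$ of $\lambda$ for which $q_{e_2}$ is non-singular, and let $f_0=x^2y$ in the dual coordinates. Then $T(e_1,v,v)=2xy/3$ and $T(e_2,v,v)=x^2/3$.

Let $b$ be a common zero of the forms $q_u$. The tangent to $q_{e_2}=0$ at $b$ meets $q_{e_1}=0$ transversally, at $b$ and at one further point $b'$. After rescaling $b$ and $b'$, the map $\delta(xe_1+ye_2)=xb'+yb$ satisfies $q_u(\delta v)=T(u,v,v)$. Hence it defines a line on $S(f_0)$. A singular point $(v,\delta v)$ on this line would require a non-zero $u\in \lambda$ such that $T(u,v,\cdot)=0$ and $\delta v$ lies in the kernel of $q_u$. The first condition forces $u$ and $v$ to be multiples of $e_2$, and then the second fails. By Lemma \ref{l:limit} we obtain a line $m$ in the smooth locus of $S_{\ell_\ve}$.

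The first projection $Y\to G$ is \'etale at $(\ell_\ve,m)$, again because the normal bundle is $\mathcal{O}(-1)$. The \'etale locus of this projection contains $Y^\circ$ as a dense open subset. Now $\ell\mapsto F|_\ell$ is smooth at $\ell_\ve$, and the discriminant vanishes simply at $\ve x^2y$. Hence there is a prime divisor through $(\ell_\ve,m)$ along which $D_f$ has order $1$ and $f$ is generically not a cube. It has dimension $11$, so that $D_g$ does not vanish on it, by Lemma \ref{l:dim}. This completes the proof. \qed

\section{Selmer groups of cubic twists}\label{s:selmer}

Given a binary cubic form $f$ of non-zero discriminant and an element $t\neq0$, let $C_{f,t}$ be the plane curve $f(x,y)=tz^3$. Its Jacobian $E_{f,t}$ has $j$-invariant $0$. This section is devoted to the following result.

\begin{lemma}\label{l:selmer}
Let $f,g$ be irreducible binary cubic forms over a number field $L$, such that $-3,D_f,D_g$ are independent in $L^*/L^{*2}$. Assume that the surface $f(x,y)=g(z,w)$ has points everywhere locally. Then there is a quadratic extension $K/L$, split at every infinite place, and an element $t\in K^*$ with the following properties. The curves $C_{f,t}$ and $C_{g,t}$ have points over every completion of $K$, and both $E_{f,t}$ and $E_{g,t}$ satisfy \eqref{eq:sel}.
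\end{lemma}

\subsection{Local conditions}
For the moment let $K$ be any number field over which $f,g$ are irreducible and $-3,D_f,D_g$ are independent modulo squares. We set up notation for $f$ and use the same notation for $g$. All dimensions are taken over $\FF_3$.

Let $\omega$ be a primitive cube root of unity. The three points of $C_{f,t}$ with $z=0$ are the fixed points of the automorphism $z\mapsto\omega z$. They form a torsor under $A=E_{f,t}[1-\omega]$. This identifies $A$ with the alternating group on the roots of $f$. Thus $A$ is independent of $t$, and the Galois group acts on it through $K(\sqrt{D_f})$. The class $\beta\in H^1(K,A)$ of this torsor is non-zero, and its image in $H^1(K,E_{f,t})$ is the class of $C_{f,t}$.

Put $E'_{f,t}=E_{f,t}/A$. The dual isogeny has kernel $A'=\mathrm{Hom}(A,\mu_3)$, on which the Galois group acts through $K(\sqrt{-3D_f})$. In particular $A(K)=A'(K)=0$. For each place $v$ let
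$$
\cL_v=\ker\left(H^1(K_v,A)\to H^1(K_v,E_{f,t})\right).
$$
This is the image of $E'_{f,t}(K_v)$, and it depends only on the class of $t$ in $K_v^*/K_v^{*3}$. Its annihilator under local duality is the corresponding subgroup of $H^1(K_v,A')$. Let $\Sel_f\subset H^1(K,A)$ and $\Sel'_f\subset H^1(K,A')$ be the Selmer groups defined by these conditions. Cassels' formula \cite{cassels8} states that
\begin{equation}\label{eq:cassels}
d_f:=\dim\Sel_f-\dim\Sel'_f=\sum_v\left(\dim\cL_v-\dim A(K_v)\right).
\end{equation}

We call a finite place $v$ \emph{good} if $v\nmid6$, the forms $f,g$ are integral at $v$, and $D_f,D_g$ are units at $v$.

\begin{lemma}\label{l:local}
Let $v$ be good.
\begin{enumerate}
\item If $3\mid v(t)$ then $\cL_v=H^1_\ur(K_v,A)$, the term in \eqref{eq:cassels} vanishes, and $C_{f,t}(K_v)\neq\emptyset$.
\item If $3\nmid v(t)$ then $\dim\cL_v=\dim A'(K_v)$ and $\cL_v\cap H^1_\ur(K_v,A)=0$.
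\item If $-3$ is a square in $K_v$ and $D_f$ is not, then $H^1(K_v,A)$ and $H^1(K_v,A')$ vanish, and $C_{f,t}(K_v)\neq\emptyset$ for every $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the case of good reduction. Part (3) follows from the local Euler characteristic formula, since $A(K_v)=A'(K_v)=0$.

In part (2), inertia acts on the $3$-power torsion of $E_{f,t}$ and $E'_{f,t}$ through the full group generated by $\omega$. The invariants are $A$ and $A'$. Since $v\nmid 3$, it follows that $\cL_v$ is the image of $A'(K_v)$. The preimages in $E_{f,t}$ of a non-zero point of $A'$ are $3$-torsion points outside $A$, and none is fixed by inertia. Hence the class of such a point is ramified.
\end{proof}

By a \emph{system} we mean a finite set $S$ of places, containing all those that are not good, together with elements $t_v\in K_v^*$ for $v\in S$. It is \emph{soluble} if $C_{f,t_v}$ and $C_{g,t_v}$ have $K_v$-points for every $v\in S$. A system determines Selmer groups $\Sel_f,\Sel_f',\Sel_g,\Sel_g'$, by using $t_v$ at $v\in S$ and the unramified conditions elsewhere. The independence of the discriminants ensures that every system is realised by a global twist.

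\begin{lemma}\label{l:realise}
For any system there exists $t\in K^*$ with the same four Selmer groups. If the system is soluble then $C_{f,t}$ and $C_{g,t}$ have points everywhere locally.
\end{lemma}

\begin{proof}
Choose $t_0\in K^*$ with $t_0\in t_vK_v^{*3}$ for $v\in S$, and let $\mathfrak a$ be the part of the ideal $(t_0)$ that is prime to $S$. Let $\mathfrak m$ be a modulus supported on $S$, such that any element congruent to $1$ modulo $\mathfrak m$ is a cube at each $v\in S$. The class field of the ray class group modulo cubes has $3$-power degree. It is therefore linearly disjoint from $K(\sqrt{-3},\sqrt{D_f},\sqrt{D_g})$.

By Chebotarev's theorem there is a prime $\mathfrak q\notin S$ in the ray class of $\mathfrak a$ modulo cubes, at which $-3$ is a square and neither $D_f$ nor $D_g$ is. Write $\mathfrak q\mathfrak a^{-1}\mathfrak b^3=(c)$, with $c\equiv1\bmod\mathfrak m$, and put $t=ct_0$. Then $t\in t_vK_v^{*3}$ for $v\in S$, and $3\mid v(t)$ at every other place except $\mathfrak q$. We conclude by parts (1) and (3) of Lemma \ref{l:local}.
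\end{proof}

In particular \eqref{eq:cassels} holds for any system, with the sum taken over $S$, and $\beta\in\Sel_f$ if the system is soluble. To \emph{adjoin} a place $v\notin S$ will mean to add it to $S$ and take $t_v$ to be a uniformiser. This preserves solubility provided that $f$ and $g$ both have a root over $K_v$.

\subsection{Proof of Lemma \ref{l:selmer}}

The surface $f=g$ is smooth, and so its local points are Zariski dense. Hence $f$ and $g$ take a common non-zero value over every completion of $L$, which gives a soluble system over $L$. Let $K/L$ be a quadratic extension that is split at every place of this system and ramified at some good place. Over $K$ the forms $f,g$ remain irreducible and $-3,D_f,D_g$ remain independent. We lift the system to $K$ by using the same $t_v$ at both places above $v$. Then \eqref{eq:cassels} shows that $d_f$ and $d_g$ are even.

Our first step is to arrange that $d_f=d_g=1$. Consider the Galois group over $K$ of the field generated by $\sqrt{-3}$ and the roots of $fg$. It has an element of $2$-power order which negates $\sqrt{-3}$ and acts with prescribed signs on $\sqrt{D_f}$ and $\sqrt{D_g}$. Such an element fixes a root of $f$ and a root of $g$. Adjoining a place with this Frobenius element therefore preserves solubility. By Lemma \ref{l:local}(2), it increases $d_f$ by $1$ if $\sqrt{D_f}$ is negated, and decreases $d_f$ by $1$ otherwise. The same holds for $g$. We may thus change $(d_f,d_g)$ by any of the four vectors $(\pm1,\pm1)$, and so reach $(1,1)$.

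Now suppose that $\Sel'_f$ contains an element $\xi'\neq0$. Then $\dim\Sel_f\geq2$, and we may choose $\xi\in\Sel_f$ independent of $\beta$. Over $M=K(\sqrt{-3},\sqrt{D_f})$ the classes $\beta,\xi,\xi'$ become characters of order $3$. These are independent. Indeed, restriction to $M$ is injective, and $\Gal(M/K)$ acts on $\xi'$ through a different character from that for $\beta$ and $\xi$. Since $\sqrt{D_g}\notin M$, Chebotarev's theorem provides a place $v\notin S$, split completely in $M$, such that
$$
\beta_v=0,\qquad \xi_v\neq0,\qquad \xi'_v\neq0,\qquad D_g\notin K_v^{*2}.
$$
Both $f$ and $g$ have a root over $K_v$, and we adjoin $v$. By Lemma \ref{l:local}, this leaves $\Sel_g$, $\Sel_g'$ and $d_f$ unchanged.

Let $\eta$ belong to the new group $\Sel_f$. Its local pairing with $\xi'$ vanishes at every place other than $v$, and so at $v$ as well, by reciprocity. Now $\xi'_v$ spans $H^1_\ur(K_v,A')$, whose annihilator is $H^1_\ur(K_v,A)$. Thus $\eta_v$ is unramified, and Lemma \ref{l:local}(2) gives $\eta_v=0$. It follows that the new group $\Sel_f$ is contained in the old one and does not contain $\xi$.

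After finitely many such steps we have $\dim\Sel_f=1$ and $\Sel_f'=0$. We then repeat the process with the roles of $f$ and $g$ exchanged, which does not disturb these two groups. Let $t$ be given by Lemma \ref{l:realise} for the resulting system. Since $A(K)=A'(K)=0$, we have $E_{f,t}(K)[3]=0$ and an exact sequence
$$
0\to\Sel_f\to\Sel_3(E_{f,t}/K)\to\Sel_f'.
$$
Hence $E_{f,t}$ satisfies \eqref{eq:sel}, and likewise so does $E_{g,t}$. \qed

\section{Return to the cubic hypersurface}\label{s:end}

We now assume that $F$ has integer coefficients and that $X$ has points everywhere locally.

\subsection{Choice of a line}

\begin{lemma}\label{l:choice}
Any non-empty open subset of $G(\RR)$ contains a line $\ell\in G^\circ(\QQ)$ with the following properties. A line $m\subset S_\ell$ has a field of definition $L$ of degree $16$. The elements $-3,D_f,D_g$ are non-zero and independent in $L^*/L^{*2}$. The surface $f+g=0$ has points over every completion of $L$.
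\end{lemma}

\begin{proof}
We take $\ell$ to be spanned by two integer vectors, which we regard as a point $\mathbf a\in\ZZ^{16}$. By Lemma \ref{l:irred}, adjoining $\sqrt{-3},\sqrt{D_f},\sqrt{D_g}$ to the function field of $Y^\circ$ over $\QQ$ gives an irreducible cover of $G$ of degree $128$. It stays irreducible on pulling back to $\AA^{16}$. By Hilbert's irreducibility theorem, in the quantitative form due to Cohen \cite{cohen}, the assertions about the degree and the discriminants hold for all but $o(P^{16})$ points with $|\mathbf a|\leq P$.

Consider the pairs of vectors that are linearly dependent, or that span a line as in Lemma \ref{l:codim}. They form a constructible subset of $\AA^{16}$ over $\ZZ[1/6]$. For all primes $p$ beyond some $p_0$, its fibre at $p$ lies in the reduction of a fixed variety $\mathcal Z$ of codimension at least $2$. For $p\leq p_0$ we ask that $\ell$ should meet $X$ transversally at a $\QQ_p$-point. This is a non-empty open condition on $\mathbf a\in\ZZ_p^{16}$, since $X(\QQ_p)\neq\emptyset$. For $p>p_0$ we ask that $\mathbf a\bmod p$ should lie outside $\mathcal Z$. If $p_0$ is large enough then Ekedahl's sieve \cite{ekedahl} produces $\gg P^{16}$ points with $|\mathbf a|\leq P$ which satisfy all these conditions and lie in any given non-empty open cone. We may therefore choose one outside the exceptional set above.

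It remains to check local solubility at a place $w$ of $L$. This is clear if $w$ is infinite or lies above a prime $p\leq p_0$, since $f$ then has a root over $L_w$. Otherwise, choose a basis for the lattice of integral vectors in $m$ over $L_w$. The reduction of $m$ is orthogonal to the reduction of $\ell$. By our choice of $\mathbf a$, the reduction $\bar g$ is non-zero and $\bar f$ is not geometrically a cube. If $\bar f$ has a double root then it has a simple root over the residue field, which lifts. If not, let $c\neq0$ be a value of $\bar g$. The smooth cubic curve $\bar f(x,y)+cz^3=0$ has a point over the residue field, and this lifts to a point of $f+g=0$ by Hensel's lemma.
\end{proof}

\subsection{Deduction of Theorem \ref{t:main}}\label{s:deduce}

Let $\ell,m,L$ be as in Lemma \ref{l:choice}. We begin by showing that
\begin{equation}\label{eq:down}
X(L)\neq\emptyset\ \Longrightarrow\ X(\QQ)\neq\emptyset.
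\end{equation}
The pencil of quadrics through $S_\ell$ has five singular members, each of rank $4$. One of them is defined over a field of degree $1$, $2$, $4$ or $5$. After at most two quadratic extensions, one of its two families of planes is parameterised by $\PP^1$ and cuts out a pencil of conics on $S_\ell$. This pencil has four singular members, one of which is defined after a further extension of degree $1$, $2$ or $4$. Its components are defined after at most one more quadratic extension. Since the lines of $S_\ell$ are all conjugate, the top field of this tower contains a copy of $L$. Repeated use of Lemma \ref{l:descent} now gives \eqref{eq:down}.

If $f$ or $g$ is reducible over $L$ then $X(L)\neq\emptyset$ and we are done. Otherwise we apply Lemma \ref{l:selmer} to $f$ and $-g$. This yields a field $K$ of degree $32$ and an element $t\in K^*$ such that $E_{f,t}$ and $E_{-g,t}$ satisfy \eqref{eq:sel}. If either curve has only finitely many $K$-points then the second alternative of the theorem holds.

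Suppose instead that both have positive rank. Then \eqref{eq:sel} shows that their Tate--Shafarevich groups have no $3$-torsion. The curves $C_{f,t}$ and $C_{-g,t}$ are everywhere locally soluble and their classes are killed by $3$. Hence they have $K$-points. These points have $z\neq0$, since $f$ and $g$ are irreducible over $K$. Thus there are vectors $a\in\ell$ and $b\in m$ over $K$ with $F(a)=t$ and $F(b)=-t$. We have $\ell\cap m=0$, since $f$ is not a cube. Therefore $a+b\neq0$ and
$$
F(a+b)=F(a)+F(b)=0.
$$
It follows from Lemma \ref{l:descent} that $X(L)\neq\emptyset$, and from \eqref{eq:down} that $X(\QQ)\neq\emptyset$. \qed

\subsection{Deduction of Theorem \ref{t:real}}

The infinite places of $L$ split in $K$. By Lemma \ref{l:choice}, it is therefore enough to find $\ell\in G^\circ(\RR)$ for which all $16$ lines of $S_\ell$ are real, this being an open condition. For a line $\lambda\subset X$ of the first type let $\Phi_\lambda(u)=\det q_u$. This is a cubic form on $\lambda$, defined up to a non-zero scalar. Theorem \ref{t:real} is a consequence of the next two results.

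\begin{lemma}
Assume that $X$ contains a real line $\lambda$ of the first type for which $\Phi_\lambda$ has three distinct real roots. Then there exists $\ell\in G^\circ(\RR)$ such that every line of $S_\ell$ is real.
\end{lemma}

\begin{proof}
The hypothesis implies that \eqref{eq:diag} holds over $\RR$. We claim that there are real forms $l_4,l_5$ for which the numbers $\gamma_i$ in \eqref{eq:gamma} are non-zero and all have the same sign. An indefinite binary quadratic form can take arbitrarily prescribed signs at three distinct points of $\PP^1(\RR)$. Applying this to $[\,\cdot\,,l_4][\,\cdot\,,l_5]$, we can make $\gamma_1,\gamma_2,\gamma_3$ agree in sign. Replacing $l_j$ by $-l_j$ changes the sign of every $\gamma_i$ except $\gamma_j$. The claim follows on adjusting the signs of $l_4$ and $l_5$.

For $f_0=-l_4^3-l_5^3$ the lines \eqref{eq:16} are now all real. By the implicit function theorem, the family in Lemma \ref{l:limit} can be taken to be real analytic in $s$. We may then take $\ell=\ell_\ve$ for any small real $s\neq0$.
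\end{proof}

\begin{lemma}
The hypothesis of the preceding lemma holds for every real form $F$ in a dense Zariski open set.
\end{lemma}

\begin{proof}
If a pair of ternary quadratic forms spans only singular conics, then these conics have a common singular point or a common line. Such pairs have codimension $4$. Fix $\lambda$ and consider the cubic forms that vanish on $\lambda$ and have a given value of $B(\lambda,\lambda,\cdot)$, with $\dim V_\lambda=5$. The map from these forms to the pencil $(q_u)$ is affine linear and surjective. Hence, for general $F$, the lines in $X$ that are of the second type or have $\Phi_\lambda=0$ form a set of dimension at most $4$.

It is six conditions on a $\PP^4\subset\PP^7$ to contain a given line. We may therefore choose a real $\PP^4$ which contains none of these lines and meets $X$ in a smooth cubic threefold. Let $\Sigma$ be the Fano surface of this threefold. By Clemens and Griffiths \cite{CG}, the surface $\Sigma(\CC)$ has Euler characteristic $27$, and the tangent bundle of $\Sigma$ is isomorphic to the tautological bundle, whose fibre at $\lambda$ is $\lambda$. Both bundles are defined over $\RR$, and so they are isomorphic over $\RR$. The closed surface $\Sigma(\RR)$ has odd Euler characteristic, and hence carries no continuous field of tangent lines.

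Suppose that no $\lambda\in\Sigma(\RR)$ has three distinct real roots of $\Phi_\lambda$. Then each $\Phi_\lambda$ is the product of a real linear form and a non-zero semi-definite quadratic form. The linear factor is unique up to a scalar, and so by compactness its kernel varies continuously with $\lambda$. This gives a field of tangent lines on $\Sigma(\RR)$, which is a contradiction.
\end{proof}

\end{document}
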